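\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\Mh}{M_{\rm hyp}}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\title[Rigidity of zeros of quantum chaotic sections]{Rigidity of the local
distribution of zeros of quantum chaotic sections of positive line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study eigensections of quantum maps on powers $L^N$ of a positive line
bundle at the Planck scale $N^{-1/2}$. Wherever the classical map has nonzero
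Lyapunov exponents, every local limit of every sequence of eigensections is
the sum of a field of zero entropy and a multiple of an independent Gaussian
entire function. No genericity or randomness is assumed. It follows that if a
nonvanishing limit has a zero divisor of completely positive entropy, then
that divisor has the universal law found for random polynomials. We also show
that eigensections are locally Gaussian, with no loss of mass, exactly when
they are asymptotically orthogonal to all sequences of zero entropy, and that
chaotic evolution makes every subgaussian ensemble of sections locally
Gaussian.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the arrangement of the zeros of quantum chaotic
eigensections at the scale of their mean spacing. The problem is easiest to
state on the sphere. A quantized area preserving map acts unitarily on
polynomials of degree $N$. If the map is ergodic, the zeros of almost all
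eigenpolynomials spread uniformly over the sphere, as do those of a Gaussian
random polynomial \cite{NV,SZ}. The physics literature \cite{Be,LV,BBL,Ha}
predicts much more. After magnification by $\sqrt N$ about a random point, the
zeros of a single eigenpolynomial should be distributed like those of the
Gaussian entire function $\sum\zeta_ju^j/\sqrt{j!}$. Some hypothesis is
needed, since the cat map on the torus has eigensections whose zeros form a
lattice \cite{No}. We ask what else can happen. The answer is that every
departure from the Gaussian model has zero entropy.

Let $(L,h)$ be a positive Hermitian line bundle over a compact complex
manifold $M$ of dimension $m$, with curvature form $\omega$. Let $U_N$ be a
quantum map on $H^0(M,L^N)$ over a smooth symplectic map $\chi$ (see
\S\ref{sec-local}). We write $\Mh$ for the set of Oseledets regular points at
which no Lyapunov exponent vanishes, and call $\chi$ {\it hyperbolic} if $\Mh$
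has full measure. Anosov maps are hyperbolic. When $m=1$, the set $\Mh$ has
positive measure as soon as $\chi$ has positive metric entropy. We use the
word {\it eigensections} for any sequence of unit vectors, defined for
infinitely many $N$, with
\begin{equation}\label{quasi}
\|U_Ns_N-\tau_Ns_N\|\to0,\qquad|\tau_N|=1 .
\end{equation}

Choose $z\in M$ at random, and magnify $s_N$ by $\sqrt N$ about $z$. Along a
subsequence, the result converges in law to a random function
$F(u)=f(u)e^{-|u|^2/2}$ on $\C^m$, with $f$ entire. We call $F$ a {\it local
limit}, and denote its conditional law given $z$ by $\nu_z$. This law is
invariant under Heisenberg translations. We call it {\it deterministic} if its
Kolmogorov--Sinai entropy under translations is zero. The local limit of
random sections is the Gaussian field
$$G(u)=e^{-|u|^2/2}\sum_\alpha\zeta_\alpha\frac{u^\alpha}{\sqrt{\alpha!}},$$
with independent standard complex Gaussian coefficients.

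\begin{theo}\label{main}
Let $F$ be any local limit of any sequence of eigensections. For almost every
$z\in\Mh$ we have, under $\nu_z$,
$$F=D+\sigma G,$$
where $D$ is deterministic, $\sigma\ge0$ is a translation invariant random
variable, and $G$ is a copy of the Gaussian field independent of $(D,\sigma)$.
\end{theo}

So any positive amount of entropy forces an exactly Gaussian summand. Since
zeros do not see the factor $\sigma$, we obtain a characterization of the
random polynomial statistics.

\begin{theo}\label{zeros}
Let $\chi$ be hyperbolic, and let $s_N$ be eigensections with a local limit
$F$ such that $F\not\equiv0$ almost surely. Then the magnified zero divisors
converge in law, along the same subsequence, to $Z_F$. If $Z_F$ has completely
positive entropy, then it has the law of $Z_G$.
\end{theo}

Completely positive entropy means that there is no nontrivial factor of zero
entropy. It is a qualitative condition, implied by triviality of the tail
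$\sigma$-algebra \cite{Co}. For example, Poisson and Ginibre statistics cannot
occur.

The Gaussian prediction concerns correlations of all orders. It turns out to
be equivalent to a linear condition on $s_N$. Call an $L^2$-bounded sequence
$v_N\in H^0(M,L^N)$ {\it deterministic} if each of its local limits is
deterministic for almost every $z$.

\begin{theo}\label{criterion}
Let $\chi$ be hyperbolic and let $s_N$ be eigensections. The following are
equivalent:
\begin{itemize}
\item[\rm i)] $\langle s_N,v_N\rangle\to0$ for every deterministic sequence
$v_N$;
\item[\rm ii)] the densities $|s_N|^2$ are uniformly integrable, and every
local limit has the form $\sigma G$.
\end{itemize}
\end{theo}

Our last result is a central limit theorem for random sections, in which chaos
takes the place of independence. Put $d_N=\dim H^0(M,L^N)$. A sequence of
random unit sections $s_N$ is {\it subgaussian} if there is a $c>0$ such that
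$E\exp(c\,d_N|\langle s_N,v\rangle|^2)\le2$ for all $N$ and all unit vectors
$v$.

\begin{theo}\label{ensembles}
Let $\chi$ be hyperbolic and let $s_N$ be subgaussian. Let $J_N\to\infty$ at
any rate, and let $j$ be uniform in $\{1,\dots,J_N\}$ and independent of
$s_N$. Then every local limit of the random sections $U_N^js_N$ has the form
$\sigma G$, with $E\sigma^2=1$.
\end{theo}

The times $J_N$ may be far longer than the Ehrenfest time. The main step in
all four proofs is to observe $F$ through Gaussian noise and to consider its
conditional covariance, which is a random operator on Fock space. This
operator has finite Hilbert--Schmidt norm per unit volume
(Lemma~\ref{filter}). Hyperbolicity then forces it to be a scalar
(Lemma~\ref{scalar}), and a scalar conditional covariance characterizes
Gaussian laws.

We do not prove that $D=0$ for any particular family of eigensections, so the
random wave conjecture itself is not settled here. Nor do we say anything
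about zeros in regions where $F\equiv0$. The examples of \S\ref{sec-theta}
show that neither term in Theorem~\ref{main} can be omitted.

We close with some comments on earlier work. Shiffman and Zelditch \cite{SZ}
proved equidistribution of zeros for random and for quantum ergodic sections.
Bleher, Shiffman and Zelditch \cite{BSZ} showed that the local correlations
for Gaussian sections are universal. Sodin \cite{So} characterized $Z_G$ among
zero sets of functions assumed to be Gaussian. Our local limits are modelled
on those of Ab\'ert, Bergeron and Le~Masson \cite{ABL} and of Ingremeau
\cite{In}.

Theorem~\ref{main} has the shape of the positive entropy rigidity theorems of
Rudolph \cite{Ru} and Lindenstrauss \cite{Li}, although the entropy here is
that of the field and not that of a semiclassical measure.
Theorem~\ref{criterion} is an analogue of the equivalence of the logarithmic
Sarnak and Chowla conjectures \cite{Ta}. Entropy and the heat equation were
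used by Backhausz and Szegedy \cite{BS} to prove Gaussianity of eigenvectors
of random regular graphs, and by Zhao \cite{Zh} to reprove Rudolph's theorem.
Bj\"orklund \cite{Bj} derives central limit theorems for Fourier transforms
from completely positive entropy. The identity behind Lemma~\ref{filter} comes
from filtering theory \cite{FKK}, and is familiar from stochastic localization
\cite{El}. The use of contraction in Lemma~\ref{scalar} follows Mautner
\cite{Ma}.

\section{Background}

\subsection{Notation}

It costs nothing to treat $k$-tuples of sections. Let $\cF$ be the space of
functions $f(u)e^{-|u|^2/2}$ with $f:\C^m\to\C^k$ entire, with the topology of
locally uniform convergence. We write $du$ for $\pi^{-m}$ times Lebesgue
measure. The kernel
$$K(u,v)=e^{u\cdot\bar v-|u|^2/2-|v|^2/2}$$
defines the orthogonal projection $P$ of $L^2(\C^m,du)$ onto Fock space $H$.
Put $e_v=K(\cdot,v)$. The Heisenberg translations
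$T_wF(u)=e^{i\Im(u\cdot\bar w)}F(u-w)$ satisfy
$$T_wT_{w'}=e^{-i\Im(w\cdot\bar w')}T_{w+w'}$$
and act irreducibly on $H$. For a real linear symplectic map $A$ of $\C^m$,
Schur's lemma gives a constant $c_A>0$ such that $S_Ag=c_AP(g\circ A^{-1})$ is
unitary on $H$. We have $S_AT_wS_A^{-1}=T_{Aw}$.

A {\it field} is a random element $F$ of $\cF$, with $E|F(0)|^2<\infty$, whose
law is invariant under all $T_w$. Taking commutators, the law is also
invariant under multiplication by $e^{i\theta}$. Each covariance
$EF^a(u)\overline{F^b(v)}$ is constant on the diagonal, hence by analyticity
is a constant multiple of $K(u,v)$. Thus the rule
$\langle F^a,e_u\rangle=F^a(u)$ extends continuously, and defines a square
integrable variable $\langle F,g\rangle$ for every $g\in{\bf H}:=H\otimes\C^k$.
For $V=T_w$ or $S_A$ we have $\langle VF,g\rangle=\langle F,V^{-1}g\rangle$.
The mean value inequality and the Borel--Cantelli lemma give, almost surely,
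\begin{equation}\label{growth}
|F(u)|=O\big((1+|u|)^{m+1}\big).
\end{equation}
In particular $PF=F$. A {\it Gaussian field} will mean a field whose $k$
components are independent copies of $G$. Its coordinates in any orthonormal
basis of $\bf H$ are independent standard complex Gaussians.

\subsection{Entropy}

On the lattice $\Lambda=\sqrt{2\pi}(\Z+i\Z)^m$, the map $\lambda\mapsto
T_\lambda$ is a group action, and entropy always refers to this action. The
{\it Pinsker algebra} of a measure preserving $\Lambda$-action is its largest
factor of zero entropy. It contains all invariant events.

The lattice $\Lambda$ has index $2^m$ in
$\sqrt{2\pi}\,\Z^m+i\sqrt{\pi/2}\,\Z^m$. Under the Bargmann transform, the
latter acts by the integer shifts and modulations of $L^2(\R^m)$, which carry
the indicator of the unit cube to an orthonormal basis. So $\bf H$ has an
orthonormal basis $\{T_\lambda g_i:\lambda\in\Lambda,\ 1\le i\le2^mk\}$. We
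identify a field with the stationary process
$$F_\lambda=\big(\langle F,T_\lambda g_i\rangle\big)_i\in\C^{2^mk},$$
and write $F_J=(F_\lambda)_{\lambda\in J}$. Shannon entropy and mutual
information are denoted by $\mathsf H$ and $\mathsf I$. We record a form of
the classical disjointness of Bernoulli and zero entropy systems.

\begin{lem}\label{disjoint}
Let $G$ be a Gaussian field defined equivariantly on a measure preserving
$\Lambda$-system. Then $G$ is independent of the Pinsker algebra of the
system.
\end{lem}

\begin{proof}
Let $\alpha$ be a finite partition of zero entropy, with translates
$\alpha_\lambda$, and let $J\subset\Lambda$ be a cube with $n$ points on a
side. For a cube $Q\subset n\Lambda$, the blocks $G_{J+\lambda}$,
$\lambda\in Q$, are independent. Hence
$$o(|Q|)=\mathsf H(\alpha_Q)\ge\mathsf I(\alpha_Q;G)\ge
\sum_{\lambda\in Q}\mathsf I(\alpha_\lambda;G_{J+\lambda})
=|Q|\,\mathsf I(\alpha;G_J).$$
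Therefore $\mathsf I(\alpha;G_J)=0$.
\end{proof}

\subsection{Quantum maps and local limits}\label{sec-local}

Let $X$ be the unit circle bundle of $L^*$, with its connection. We give $M$
and $X$ their Liouville probability measures. Sections of $L^N$ are regarded
as functions on $X$ of weight $N$, meaning that
$f(e^{i\theta}x)=e^{iN\theta}f(x)$. The Szeg\H o projection onto the
holomorphic ones is $\Pi_N$.

Suppose that $\chi$ lifts to a connection preserving automorphism $\tilde\chi$
of $X$. A {\it quantum map} is a sequence of unitary operators $U_N$ such
that, for some nowhere vanishing $a\in C^0(M)$,
\begin{equation}\label{qmap}
\sup_{\|s\|=1}\big\|U_Ns-\Pi_N\big(a\cdot(s\circ\tilde\chi^{-1})\big)\big\|
\to0 .
\end{equation}
This includes the quantizations of \cite{Ze}, which are the ones used in
\cite{SZ}. The members of a tuple of eigensections may have different
eigenvalues.

We use the Riemannian metric whose K\"ahler form is $\pi\omega$, and fix
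unitary frames $T_zM\cong\C^m$ that are smooth on an open set $M^\circ$ of
full measure. Let $A(z)$ be the matrix of $d\chi_z$. For $x\in X$ over $z$,
let $x\oplus u$ be the endpoint of the horizontal lift, starting at $x$, of
the geodesic from $z$ to $\exp_zu$. The magnification of $f$ at $x$ is
$$R_Nf(x)(u)=f\big(x\oplus u/\sqrt N\big).$$
A {\it local limit} of $s_N$ is a subsequential limit in law $(z,F)$ of
$(z,R_Ns_N(x))$, with $x$ uniform in $X$. If $s_N$ is random, we take $x$
independent of it.

A measurable family $(\nu_z)$ of laws of fields is {\it equivariant} if, for
almost every $z$, the law $\nu_{\chi(z)}$ is the image of $\nu_z$ under
$b(z)\,S_{A(z)}\otimes\tau$. Here $b(z)\ne0$ is a scalar and $\tau$ is a
diagonal unitary $k\times k$ matrix. The following facts are proved in the
Appendix.

\begin{prop}\label{limits}
Let $s_N\in H^0(M,L^N)^k$ be possibly random, with $E\|s_N\|^2$ bounded.
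\begin{itemize}
\item[\rm a)] Local limits exist. For each of them, $\nu_z$ is the law of a
field for almost every $z$. Moreover, $R_Ns_N(x\oplus w/\sqrt N)$ converges
jointly to $T_{-w}F$, locally uniformly in $w$.
\item[\rm b)] Let $f_N$ have weight $N$, with $E\|f_N\|^2$ bounded. If
$R_Nf_N\to\Phi$ in law in $L^1_{\rm loc}(\C^m)$, jointly with any other
variables, then also $R_N\Pi_Nf_N\to P\Phi$ jointly.
\item[\rm c)] Local limits of eigensections, and of the random sections
$U_N^js_N$ in Theorem~\ref{ensembles}, are equivariant.
\end{itemize}
\end{prop}

\section{Local limits of quantum chaotic sections}

In view of Proposition~\ref{limits}, Theorem~\ref{main} is the case $k=1$ of
the following statement.

\begin{theo}\label{abstract}
Let $(\nu_z)$ be an equivariant family. For almost every $z\in\Mh$, a field
$F$ with law $\nu_z$ and Pinsker algebra $\cP$ can be written, after enlarging
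the probability space, as
$$F=D+\Sigma G,\qquad D=E(F\mid\cP).$$
Here $\Sigma\ge0$ is a translation invariant, $\cP$-measurable Hermitian
matrix, and $G$ is a Gaussian field independent of $\cP$. The map $F\mapsto D$
commutes with every $T_w$. If $W$ is a Gaussian field independent of $F$, then
for every $t>0$ the field $D$ is almost surely a function of $F+t^{-1/2}W$.
\end{theo}

The set where $\rho(z)=E_{\nu_z}|F(0)|^2$ is positive is $\chi$-invariant, and
elsewhere there is nothing to prove. Dividing $F$ by $\rho(z)^{1/2}$, we may
assume that $|b(z)|=1$.

\subsection{The conditional covariance}

Regard $\bf H$ as a real Hilbert space, with real orthonormal basis $\{h_j\}$.
For a field $F$ and $t>0$, put
$$Y=F+t^{-1/2}W,\qquad\xi(g)=\sqrt2\Re\langle F,g\rangle,$$
$$B_t(g,g')=\Cov\big(\xi(g),\xi(g')\mid Y\big),\qquad
q_t(g)=\sum_jE\,B_t(g,h_j)^2 .$$
By the Cauchy--Schwarz inequality, $E|B_t(g,g')|\le C\|g\|\,\|g'\|$.

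\begin{lem}\label{filter}
For every $g\in{\bf H}$ we have $\int_0^\infty q_t(g)\,dt\le E\,\xi(g)^2$.
\end{lem}

\begin{proof}
Write $\xi_j=\xi(h_j)$, and let $\eta_j(t)=t\xi_j+\beta_j(t)$, where the
$\beta_j$ are independent Brownian motions, independent of $F$. For fixed $t$,
the variables $\eta_j(t)/t$ have the same joint law with $F$ as the real
coordinates $\sqrt2\Re\langle Y,h_j\rangle$ of $Y$. Given $\eta_1,\dots,\eta_n$
on $[0,t]$, the law of $F$ is its original law reweighted by
$\exp\sum_{j\le n}(\eta_j(t)\xi_j-t\xi_j^2/2)$. It thus depends only on the
endpoints $\eta_j(t)$.

Let $E_{t,n}$ and $\Cov_{t,n}$ refer to this law, and let $Z$ be a bounded
real function of $F$. The filtering equation \cite{FKK} states that
$$dE_{t,n}Z=\sum_{j\le n}\Cov_{t,n}(Z,\xi_j)\,d\tilde\beta_j,\qquad
d\tilde\beta_j=d\eta_j-E_{t,n}\xi_j\,dt,$$
and that the $\tilde\beta_j$ are independent Brownian motions. The It\^o
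isometry yields
$$\int_0^\infty\sum_{j\le n}E\Cov_{t,n}(Z,\xi_j)^2\,dt\le EZ^2 .$$
Now let $n\to\infty$, and then let $Z\to\xi(g)$ in $L^2$. In both limits each
conditional covariance converges in $L^1$, so Fatou's lemma applies.
\end{proof}

Call $t$ {\it admissible} if $q_t(e_0\otimes\epsilon_a)<\infty$ for each
standard basis vector $\epsilon_a$ of $\C^k$. By Lemma~\ref{filter} and
Fubini's theorem, almost every $t$ is admissible for almost every $\nu_z$. Fix
such a $t$.

\begin{lem}\label{bounded}
There is a bounded real linear map $\cC$ from $\bf H$ to square integrable
random vectors in $\bf H$ such that $B_t(g,g')=\Re\langle\cC g,g'\rangle$.
\end{lem}

\begin{proof}
If $q_t(g)<\infty$, put $\cC g=\sum_jB_t(g,h_j)h_j$. The required identity
holds because $B_t(g,\cdot)$ is continuous into $L^1$. Hence
$q_t(g)=E\|\cC g\|^2$, and $q_t$ does not depend on the basis.

Since $T_w$ and $e^{i\theta}$ preserve the law of $(F,W)$, they preserve
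$q_t$. On each $H\otimes\epsilon_a$, the form $q_t$ is therefore Hermitian and
densely defined. It is lower semicontinuous by Fatou's lemma, and so it is
closed. Its self-adjoint operator commutes with all $T_w$, and is a scalar by
irreducibility. Thus $q_t$ is bounded.
\end{proof}

We shall use the following transformation rule. If $V$ is unitary on $\bf H$,
then $VW$ has the law of $W$. So the operator attached to the law of $VF$ is
distributed as $V\cC V^{-1}$.

\subsection{The effect of hyperbolicity}

\begin{lem}\label{scalar}
For almost every $z\in\Mh$ we have $\cC=I\otimes c$ under $\nu_z$, where $c$
is a Hermitian $k\times k$ matrix that is a translation invariant function of
$Y$.
\end{lem}

\begin{proof}
Write $\cC=C+C'$, with $C$ complex linear and $C'$ conjugate linear. Let
$C_{ab}$ and $C'_{ab}$ be their matrix entries, acting on $H$. For $w\in\C^m$
and a unit vector $g\in H$, put
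$$\Delta_z(w)=\sum_{a,b}E\|T_wC_{ab}T_w^{-1}g-C_{ab}g\|^2
+\sum_{a,b}E\|T_wC'_{ab}T_wg-C'_{ab}g\|^2 .$$
This is continuous in $w$ by Lemma~\ref{bounded}, and $\Delta_z(0)=0$.

We claim that $\Delta_z(w)$ does not depend on $g$. Replace $g$ by $T_vg$, and
replace $\cC$ by $T_v\cC T_v^{-1}$, which has the same law. The effect is to
replace $T_w$ by $T_v^{-1}T_wT_v=e^{i\theta}T_w$. The phase cancels in the
first sum by linearity, and in the second by conjugate linearity. So the right
side is a bounded Hermitian form in $g$ that is invariant under all $T_v$, and
the claim follows from Schur's lemma.

Apply the transformation rule with $V=b(z)S_{A(z)}\otimes\tau$. Each matrix
entry is conjugated by $S_{A(z)}$ and multiplied by a constant of modulus one.
Using the unit vector $S_{A(z)}g$ at the point $\chi(z)$, we get
\begin{equation}\label{invariance}
\Delta_{\chi(z)}(A(z)w)=\Delta_z(w).
\end{equation}

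Let $E^s$ and $E^u$ be the stable and unstable Oseledets spaces at $z$. Given
$\varepsilon>0$, the sets
$$\Big\{z:\ \sup_{|w|\le1/l}\Delta_z(w)\le\varepsilon\Big\},\qquad
l=1,2,\dots,$$
cover almost every point. By Poincar\'e recurrence, almost every $z$ returns
to one of them infinitely often in both directions of time. For $w\in E^s$ we
have $d\chi^nw\to0$ as $n\to+\infty$, so (\ref{invariance}) gives
$\Delta_z(w)\le\varepsilon$. The same holds for $w\in E^u$, with
$n\to-\infty$. Hence $\Delta_z=0$ on $E^s\cup E^u$.

These two spaces span $\C^m$, so $C_{ab}$ commutes with every $T_w$. For any
bounded random variable $Z$, the bounded operator $g\mapsto E(ZC_{ab}g)$ is
then a scalar. Therefore $C_{ab}g=c_{ab}g$ almost surely, where
$c_{ab}=\langle C_{ab}e_0,e_0\rangle$.

Since $E^s$ and $E^u$ are complementary Lagrangian subspaces, there are
$w\in E^s$ and $w'\in E^u$ with $T_wT_{w'}=iT_{w'}T_w$. Then
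\begin{align*}
C'_{ab}=T_wT_{w'}C'_{ab}T_{w'}T_w
&=(iT_{w'}T_w)\,C'_{ab}\,(-iT_wT_{w'})\\
&=-T_{w'}T_wC'_{ab}T_wT_{w'}=-C'_{ab},
\end{align*}
so $C'=0$. The matrix $c$ is Hermitian because $B_t$ is symmetric. It is
invariant because translating $Y$ by $T_w$ conjugates $\cC$ by $T_w$.
\end{proof}

\subsection{Proof of Theorem~\ref{abstract}}

Fix $z$ such that Lemma~\ref{scalar} holds for a sequence of values $t\to0$.
For such a $t$, let $\cT$ be the tail $\sigma$-algebra of the process
$(Y_\lambda)$. All $\sigma$-algebras are taken modulo null sets. Invariant
functions are tail measurable, so $c$ is $\cT$-measurable. Given $F$, the
$Y_\lambda$ are independent, so $\cT\subset\sigma(F)$ by Kolmogorov's
zero--one law.

\medskip\noindent{\it Step 1: $F$ is Gaussian given $\cT$.} Let
$J\subset\Lambda$ be finite, and condition on $Y_{J^c}$. In real coordinates,
$Y_J$ has a smooth positive density $p$, namely the convolution of the
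conditional law of $F_J$ with a Gaussian of covariance $t^{-1}I$.
Differentiating twice under the integral sign gives
$$\operatorname{Hess}\log p(y)=t^2\Cov(F_J\mid Y_J=y,\,Y_{J^c})-tI .$$
By Lemma~\ref{scalar}, the right side is $I\otimes(t^2c-t)$ for almost every
$y$, and $c$ is determined by $Y_{J^c}$. So $\log p$ is quadratic. That is,
given $Y_{J^c}$, the vectors $Y_\lambda$ with $\lambda\in J$ are independent
Gaussians, with covariance $I\otimes(t-t^2c)^{-1}$ and certain means
$\mu_\lambda^J$.

If $\lambda\in J\subset J'$, this conditional independence for $J'$ shows that
$\mu_\lambda^J=\mu_\lambda^{J'}$. The means are therefore $\cT$-measurable,
and the same description holds conditionally on $\cT$. Now $W$ is independent
of $\sigma(F)\supset\cT$. Dividing characteristic functions, we find that $F$
is Gaussian given $\cT$, with mean $D=E(F\mid\cT)$ and covariance
$I\otimes\Sigma^2$, where
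$$\Sigma^2=(t-t^2c)^{-1}-t^{-1}.$$
Adjoining an independent Gaussian field to supply the components in
$\ker\Sigma$, we obtain $F=D+\Sigma G$, with $G$ a Gaussian field independent
of $\cT$.

\medskip\noindent{\it Step 2: $\cT$ is canonical.} Let $\cT'$ be the tail
algebra obtained from another of our values of $t$, or from a translate of our
basis by some $T_w$. Given $\cT$, the coordinates of $F$ in any orthonormal
basis adapted to the tensor product $H\otimes\C^k$ are independent in the
$H$-index. (We take the $g_i$ to be tensor products.) The zero--one law gives
$\cT'\subset\cT$, and by symmetry $\cT'=\cT$. It follows that $F\mapsto D$
commutes with all $T_w$, and that $\Sigma$ is invariant.

It also follows that $\cT\subset\sigma(Y)$ for arbitrarily small $t$. This
then holds for all $t$, since an observation with smaller $t$ is obtained from
one with larger $t$ by adding independent noise.

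\medskip\noindent{\it Step 3: $\cT=\cP$.} Let $\alpha$ be a finite
$\cT$-measurable partition, and let $t,\varepsilon>0$. Choose a finite
partition $\beta$, depending on $Y_J$ for some finite $J$, with
$\mathsf H(\alpha\mid\beta)\le\varepsilon$. Since $\alpha$ is a function of
$F$, for a cube $Q\subset\Lambda$ we have
\begin{align*}
\mathsf H(\alpha_Q)&\le\mathsf I(\alpha_Q;\beta_Q)+\varepsilon|Q|
\le\mathsf I(F;Y_{Q+J})+\varepsilon|Q|\\
&\le t\,|Q+J|\,E|F_0|^2+\varepsilon|Q|.
\end{align*}
The last inequality is Shannon's capacity bound for the Gaussian channel. So
the entropy of $\alpha$ is at most $tE|F_0|^2+\varepsilon$, and hence is zero.
Thus $\cT\subset\cP$. On the other hand, $\cP\subset\cT\vee\sigma(G)$, and
$\cP$ is independent of $G$ by Lemma~\ref{disjoint}. Therefore $\cP=\cT$.\qed

\section{Zeros of quantum chaotic sections}

We first note that convergence of sections gives convergence of zeros. Choose
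holomorphic coordinates tangent to $\exp_z$, and a holomorphic frame of $L$ of
norm $\exp(-|u|^2/2+O(|u|^3))$. In these terms, $R_Ns_N\to fe^{-|u|^2/2}$ says
that the magnified holomorphic representatives of $s_N$ converge locally
uniformly to $f$. By Hurwitz's theorem their divisors converge to $Z_F$ when
$k=1$ and $F\not\equiv0$. For $k>1$, the common zero sets converge smoothly
when $0$ is a regular value of $f$.

\subsection{Proof of Theorem~\ref{zeros}}

We use two elementary remarks.
\begin{itemize}
\item[\rm i)] If $F\not\equiv0$ satisfies (\ref{growth}), then
$\int_{|u|<r}\big|\log|f|\big|\,du=O(r^{2m+2})$. This is because the averages
of $\log|f|$ over these balls increase with $r$. A pluriharmonic function with
such a bound is a polynomial.
\item[\rm ii)] A random real polynomial whose law is invariant under
translation by $\Lambda$ is almost surely constant. Indeed, a nonconstant one
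tends to infinity in absolute value along a subset of $\Lambda$ of density
one.
\end{itemize}

The law of $Z_F$ has completely positive entropy, so it is ergodic. It
therefore agrees with the law of $Z_F$ under $\nu_z$ for almost every $z$. Fix
such a $z$ at which Theorem~\ref{abstract} holds.

Let $F$ and $F'$ have law $\nu_z$, have the same divisor, and be conditionally
independent given that divisor. Their joint law is $\Lambda$-invariant. The
function $\log|F'/F|$ is pluriharmonic and stationary, so it is constant by
(i) and (ii). Thus $F'=\kappa F$, with $\kappa\ne0$ an invariant random
variable.

Let $\tilde\cP$ be the Pinsker algebra of the joint system. By
Lemma~\ref{disjoint}, the Gaussian summands of $F$ and $F'$ have conditional
mean zero given $\tilde\cP$. Hence
$$D'=E(F'\mid\tilde\cP)=\kappa E(F\mid\tilde\cP)=\kappa D .$$
So $D$ and $D'$ have the same zero set. As they are conditionally independent
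copies, this zero set is a function of $Z_F$. It has zero entropy, so by
hypothesis it is almost surely a fixed set. Being translation invariant, it is
either empty or all of $\C^m$.

If it were empty, (i) would show that $\log|D|$ is a pluriharmonic polynomial
minus $|u|^2/2$, contrary to (ii). Hence $D=0$, and $F=\sigma G$ with
$\sigma>0$.\qed

\subsection{Simultaneous zeros}

Positive entropy also gives a version of the equidistribution theorem of
\cite{SZ} in higher codimension, whether or not $D$ vanishes. For a $k$-tuple
$s_N$, let $Z_{s_N}$ be the current of integration over the components of
codimension $k$ of its common zero set.

\begin{prop}
Let $\chi$ be hyperbolic, and let $s_N$ be $k$-tuples of eigensections, with
$k\le m$. If $\Sigma$ is almost surely invertible in every local limit, then
$N^{-k}Z_{s_N}\to\omega^k$ weakly.
\end{prop}

\begin{proof}
Pass to a subsequence with a local limit. Let $Z_j$ be the zero current of
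$(F^1,\dots,F^j)$, with $Z_0=1$. Given $\cP$, the $1$-jet of $f$ at each point
is a nondegenerate Gaussian. A singular zero imposes $m+1$ complex conditions
on this jet, so almost surely there is none.

Let $Z_{j,N}$ be the current defined by the first $j$ sections. B\'ezout's
inequality gives
\begin{equation}\label{bezout}
N^{-j}(Z_{j,N},\omega^{m-j})\le\int_M\omega^m .
\end{equation}
The pairing of $N^{-j}Z_{j,N}$ with a strongly positive test form is, up to
$o(1)$, the average over $z$ of the corresponding pairings in the magnified
picture, localized by a radial bump function. Fatou's lemma now has two
consequences. First, $EZ_j$ has locally finite mass under $\nu_z$ for almost
every $z$; it has constant coefficients by stationarity. Second, every limit
of $N^{-k}Z_{k,N}$ dominates the form $z\mapsto E_{\nu_z}Z_k$. In view of
(\ref{bezout}), it suffices to prove that
$$EZ_j\ge\omega_0\wedge EZ_{j-1},\qquad\text{where }\
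\omega_0=dd^c\tfrac12|u|^2,\quad dd^c=\tfrac i\pi\partial\bar\partial .$$

Let $\psi=\log|F^j|$ and $r>0$. By the Poincar\'e--Lelong formula,
$$Z_j=dd^c\big(\min(\psi,r)Z_{j-1}\big)
+\big(dd^c(\psi-r)^++\omega_0\big)\wedge Z_{j-1}.$$
The second term is positive, and it equals $\omega_0\wedge Z_{j-1}$ where
$\psi<r$. To treat the first term, restrict to the invariant event
$\Sigma\ge\varepsilon I$. Given $\cP$ and $F^1,\dots,F^{j-1}$, the variable
$F^j(u)$ is complex Gaussian with variance at least $\varepsilon^2$. So the
conditional mean of $|\min(\psi,r)|$ is bounded. The current
$\min(\psi,r)Z_{j-1}$ thus has a finite expectation, which has constant
coefficients and is annihilated by $dd^c$. Take expectations, and let
$r\to\infty$ and $\varepsilon\to0$.
\end{proof}

\section{Zeros of theta functions}\label{sec-theta}

We illustrate Theorem~\ref{main} on the square torus, with $L$ of degree one
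and $\chi$ a hyperbolic element of the theta group. Here $X$ is a Heisenberg
nilmanifold, and (\ref{qmap}) holds with no error and with $a$ constant
\cite[Theorem~D]{Ze}.

The theta function $\vartheta$ spanning $H^0(M,L)$ is an eigensection. The
Heisenberg dilation by an odd integer $n$ commutes with $\tilde\chi$ and with
the Szeg\H o projection. So $\vartheta_n(z)=\vartheta(nz)$ is an exact
eigensection of level $N=n^2$, with an eigenvalue $\tau$ independent of $n$.
These are crystalline states of the kind found in \cite{No}. Their local limit
is a random translate $\Theta$ of a magnification of $\vartheta$. It is
deterministic, and its zeros form a lattice.

Next let $\gamma_N$ be the Gaussian section with covariance $\Pi_N/d_N$, and
put
$$\gamma_{N,J}=J^{-1/2}\sum_{0\le j<J}\tau^{-j}U_N^j\gamma_N .$$
Its covariance is $d_N^{-1}\sum_{|j|<J}(1-|j|/J)\tau^{-j}U_N^j$. For fixed
$j$, the kernel of $U_N^j$ is negligible away from the graph of $\chi^j$. So
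the magnifications of $\gamma_{N,J}$ at two typical points converge to
independent copies of $G$. By the second moment method, there are realizations
of asymptotic norm one whose joint local limit with $\vartheta_n$ is
$(\Theta,G)$, with the two fields independent. The error in (\ref{quasi}) is
$O(J^{-1/2})$. Letting $J\to\infty$ slowly, we obtain eigensections in the
sense of (\ref{quasi}) with local limit $\sqrt{1-\sigma^2}\,\Theta+\sigma G$,
for any $\sigma\in[0,1]$.

\section{Deterministic sequences and random sections}

Both remaining proofs turn a function of a local limit back into a section.
Let $y_N$ be sections with local limit $(z,Y)$. Let $\Psi$ be a bounded
continuous function on $M\times\cF$, supported over a compact subset of
$M^\circ$, with $\Psi(z,e^{i\theta}Y)=e^{i\theta}\Psi(z,Y)$. We call such a
$\Psi$ a {\it test functional}. By averaging over $\theta$, test functionals
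are dense among the square integrable functions with this homogeneity.

The function $x\mapsto\Psi(z,R_Ny_N(x))$ has weight $N$. Let $\Psi[y_N]$ be
its projection by $\Pi_N$. By Proposition~\ref{limits}, the local limit of
$\Psi[y_N]$ is $P\Phi$, where $\Phi(u)=\Psi(z,T_{-u}Y)$. If $s_N$ converges
jointly to $F$, then
\begin{equation}\label{lift}
E\langle s_N,\Psi[y_N]\rangle\to EF(0)\overline{\Psi(z,Y)},\qquad
\limsup E\|\Psi[y_N]\|^2\le E|\Psi(z,Y)|^2 .
\end{equation}
In this section, expectations for local limits include the average over $z$.

\subsection{Proof of Theorem~\ref{criterion}}

Assume (ii), and let $v_N$ be deterministic. Pass to a joint local limit
$(\sigma G,F')$. The products $s_N\bar v_N$ are uniformly integrable, so
$\langle s_N,v_N\rangle\to E\,\sigma G(0)\overline{F'(0)}$. This is zero,
because $G$ is independent of $(\sigma,F')$ by Lemma~\ref{disjoint}.

Now suppose that (ii) fails. We construct $v_N$ along a subsequence, and set
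$v_N=0$ elsewhere. If $|s_N|^2$ is not uniformly integrable, there are sets
$\Omega_N\subset M$ with volume tending to zero and
$\int_{\Omega_N}|s_N|^2\ge\delta>0$. The functions $1_{\Omega_N}s_N$ tend to
zero in $L^1$. Hence $v_N=\Pi_N(1_{\Omega_N}s_N)$ has local limit $0$, by
Proposition~\ref{limits}(b), while $\langle s_N,v_N\rangle\ge\delta$.

Otherwise some local limit has $\delta=E|D(0)|^2>0$. Write $D(0)=\Psi(z,F)$,
so that $D(u)=\Psi(z,T_{-u}F)$. Choose test functionals $\Psi_l\to\Psi$ in
$L^2$. By stationarity, the corresponding fields $P\Phi_l$ converge in
probability to $PD=D$. If $l=l(N)\to\infty$ slowly enough, then
$v_N=\Psi_l[s_N]$ is bounded and has local limit $D$, so it is deterministic.
By (\ref{lift}), $\langle s_N,v_N\rangle\to EF(0)\overline{D(0)}=\delta$.\qed

\subsection{Proof of Theorem~\ref{ensembles}}

Let $s_N'=U_N^js_N$. The subgaussian hypothesis and the bound
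$\Pi_N(x,x)=O(d_N)$ show that $E|s'_N(x)|^4$ is bounded. So every local limit
has $E|F(0)|^2=1$. By Proposition~\ref{limits}(c) and Theorem~\ref{abstract},
it remains to exclude the case $\delta=E|D(0)|^2>0$.

Let $t>0$, and put $y_N=s_N'+t^{-1/2}\gamma_N$, where $\gamma_N$ is an
independent Gaussian section with covariance $\Pi_N/d_N$. The joint local
limit of $(s_N',y_N)$ is $(F,Y)$, with $Y=F+t^{-1/2}W$. By
Theorem~\ref{abstract}, $D(0)$ is a function of $(z,Y)$. Approximating it by a
test functional and using (\ref{lift}), we find sections $v_N=\Psi[y_N]$ with
$$E|\langle s'_N,v_N\rangle|\ge\delta/2,\qquad E\|v_N\|^2\le2\delta$$
for large $N$. By the Cauchy--Schwarz inequality, the unit vector $\hat v_N$
in the direction of $v_N$ satisfies
$E|\langle s_N',\hat v_N\rangle|^2\ge\delta/8$. So the event
$\mathcal E=\{|\langle s_N',\hat v_N\rangle|^2\ge\delta/16\}$ has probability
at least $\delta/16$.

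If $s_N'$ and $y_N$ were independent, $\mathcal E$ would have probability at
most $2e^{-c\delta d_N/16}$, since $s_N'$ is also subgaussian. The capacity
bound gives $\mathsf I(s_N';y_N)\le td_N$. The data processing inequality for
relative entropy therefore yields
$$\frac\delta{16}\Big(\frac{c\,\delta\,d_N}{16}-\log2\Big)\le td_N+\log2 .$$
For small $t$ and large $N$, this is false.\qed

\section{Appendix}

Here we prove Proposition~\ref{limits}. We need two standard estimates for the
Szeg\H o kernel; see \cite{BSZ} and \cite[\S\S4.1--4.2]{MM}. First, uniformly
in $x$ and locally uniformly in $u,v$,
\begin{equation}\label{scaling}
d_N^{-1}\Pi_N\big(x\oplus u/\sqrt N,\ x\oplus v/\sqrt N\big)\to K(u,v).
\end{equation}
Second, for every $l$,
\begin{equation}\label{decay}
|\Pi_N(x,y)|+N^{-1/2}|\nabla_x\Pi_N(x,y)|\le
C_lN^m\big(1+\sqrt N\,d(x,y)\big)^{-l},
\end{equation}
where $\nabla$ is the horizontal gradient and $d$ is the distance between base
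points. Under magnification, $d_N$ times the volume of $M$ tends to $du$.

We begin with (b). Fix $r_0$, and for $|u|\le r_0$ split the integral defining
$R_N\Pi_Nf_N(x)(u)$ at distance $r/\sqrt N$ from $z$, where $r\ge2r_0$. By
(\ref{scaling}), the inner part converges jointly in law to
$\int_{|v|<r}K(u,v)\Phi(v)\,dv$. By (\ref{decay}) and Schur's test, the
supremum over $u$ of the outer part has $L^2$ norm $O(1/r)$, uniformly in $N$.
The same bound holds for the outer part of $P\Phi$, since
$E\int_{|v|<r}|\Phi|^2=O(r^{2m})$ by Fatou's lemma. Letting $r\to\infty$
proves (b).

The reproducing formula $s_N=\Pi_Ns_N$, together with (\ref{decay}) and
Schur's test, bounds in $L^2$ the $C^1$ norm of $R_Ns_N(x)$ on any fixed ball.
The laws are therefore tight. By (b), each limit satisfies $F=PF$, so it lies
in $\cF$. Also $E|F(0)|^2\le\liminf E\|s_N\|^2$.

For a function $f$ of weight $N$, we have
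\begin{align*}
R_Nf\big(x\oplus w/\sqrt N\big)(u)&=
e^{-i\Im(u\cdot\bar w)+o(1)}\,R_Nf(x)\big(u+w+o(1)\big),\\
R_N(f\circ\tilde\chi^{-1})(\tilde\chi x)(u)&=
e^{o(1)}\,R_Nf(x)\big(A(z)^{-1}u+o(1)\big),
\end{align*}
locally uniformly in $u$, $w$ and $z\in M^\circ$. The phase in the first
formula is the holonomy of $L^N$ around a small geodesic triangle. For the
second formula, $\tilde\chi$ preserves horizontal curves. The image of a
geodesic of length $O(N^{-1/2})$ and the geodesic with the same endpoints
enclose an area $O(N^{-3/2})$, so the holonomy of $L^N$ around that loop tends
to $1$.

The first formula gives the convergence to $T_{-w}F$. The map
$x\mapsto x\oplus w/\sqrt N$ tends to the identity in $C^1$, locally over
$M^\circ$. Hence $(z,T_{-w}F)$ has the law of $(z,F)$. Disintegrating over
$z$, for a countable dense set of $w$, completes the proof of (a).

The point $\tilde\chi x$ is again uniform in $X$. So the second formula, with
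(b) and (\ref{qmap}), shows that the local limit of $U_Ns_N$ is
$$\big(\chi(z),\ b(z)S_{A(z)}F\big),\qquad b(z)=a(\chi(z))/c_{A(z)} .$$
For eigensections, pass to a subsequence along which the diagonal matrix of
eigenvalues converges, say to $\tau^{-1}$. By (\ref{quasi}), the same local
limit is $(z,\tau^{-1}F)$. For the sections $U_N^js_N$, applying $U_N$ changes
the law by $O(1/J_N)$ in total variation, so the same holds with $\tau=1$.
Disintegrating over $z$ gives (c).\qed

\end{document}
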